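# Moduli spaces of sheaves on surfaces: rational singularities and general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any smooth complex projective surface and in any rank, the moduli space of semistable sheaves with fixed determinant and large second Chern class has rational singularities. If the surface is minimal of general type, the moduli space is of general type.

## 1. Introduction

Fix a smooth connected complex projective surface $X$ with canonical bundle $K$, a very ample divisor $H$, a line bundle $L$ and an integer $r\ge2$. Let $M_H(c)$ be the Gieseker moduli space of $H$-semistable sheaves of rank $r$, determinant $L$ and $c_2=c$. Put $\Delta=2rc-(r-1)L^2$.

**Previous results.** For $c\gg0$, the space $M_H(c)$ is irreducible and normal, and it is a local complete intersection (lci) at stable points. This is due to Gieseker–Li [GL] and O'Grady [OG1], following Donaldson's work in rank two. Two questions remained open.

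*Are the singularities canonical?* Yamada proved results of this kind for Enriques surfaces [Y1], and in rank two for certain elliptic surfaces [Y2]. She also found, for all large $c$, singular points whose equation has quadratic part of rank one. She posed the question for elliptic surfaces, and asked how to treat such points in general [Y3, Problems 1.4 and 2.1].

*If $X$ is minimal of general type, is $M_H(c)$ of general type?* Jun Li [Li] proved this in rank two, under hypotheses that include $p_g(X)>0$ and $\dim M_H(c)$ even. O'Grady [OG2, §3] extended the argument to certain fine moduli spaces of higher rank. These proofs use a generically nondegenerate holomorphic two-form, so they do not apply when $p_g=0$ or the dimension is odd.

**New results.** Let $\mathfrak M$ be the stack of torsion-free sheaves $E$ of rank $r$ with an isomorphism $\det E\cong L$. Let $\mathfrak M(a,c)$ be the open substack where $c_2=c$ and $\mu_{\max}-\mu_{\min}\le a$, with slopes taken with respect to $H$.

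**Theorem A.** *Fix $a\ge0$ and an integer $k\ge0$. For $c\gg0$, the stack $\mathfrak M(a,c)$ is lci of dimension $\Delta-(r^2-1)\chi(\mathcal O_X)$ and has $k$-rational singularities. The sheaves with $\operatorname{Ext}^2(E,E)_0\ne0$ have codimension at least two.*

The subscript $0$ denotes the traceless part. For $k$-rationality see [CDM]. It implies rationality, and the two notions agree for $k=0$.

**Theorem B.** *For $c\gg0$, the variety $M_H(c)$ has rational singularities, and its stable locus has canonical singularities.*

**Theorem C.** *If $X$ is minimal of general type, then $M_H(c)$ is of general type for all $c\gg0$.*

Theorem C has no hypothesis on the rank, determinant, parity, geometric genus or $(-2)$-curves. Corollary 5.2 treats the $c$-dependent polarizations of Yamada's problem. We do not compute the thresholds for $c$.

**Method.** The strategy has a parallel in Bobiński's study of module varieties over canonical algebras [Bob]. In homological dimension two, singularities are governed by $\operatorname{Ext}^2$. Bobiński controls them by decomposing modules into direct sums and computing codimensions with the Euler form. A numerical inequality then gives the complete intersection property and normality.

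We use a numerical criterion with *codimension replaced by the log canonical threshold* (§2). Either the obstruction equations at a sheaf have quadratic parts of large rank, or the sheaf degenerates to a direct sum of rank one sheaves whose determinants lie in a bounded family (§3). At such a direct sum, a trace identity controls the higher order terms (§4).

## 2. A criterion for rational singularities

We use the following properties of the log canonical threshold of an ideal on a smooth variety [Laz, Ch. 9], [Mu]. They also hold for analytic germs.

* **(L1)** The threshold is monotone in the ideal, lower semicontinuous in the point, and at most the codimension of the zero locus. Also $\operatorname{lct}(\mathfrak a^2)=\frac12\operatorname{lct}(\mathfrak a)$ and $\operatorname{lct}_0(y_1^{d_1},\dots,y_n^{d_n})=\sum1/d_i$.
* **(L2)** It does not increase under pullback by a morphism of smooth varieties. This is the restriction theorem applied to the graph.
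* **(L3)** For a closed subscheme $Z\subset V$, the number $\dim V-\operatorname{lct}_z(V,Z)$ depends only on $(Z,z)$.

For a family $\mathcal E$ in $\mathfrak M$ over a scheme $S$, let $\mathcal Ob_S$ be the relative $\operatorname{Ext}^2(\mathcal E,\mathcal E)_0$, and put
$$\operatorname{Hig}(S)=\operatorname{Spec}_S\operatorname{Sym}\mathcal Ob_S .$$
This construction commutes with base change. By relative duality, its points over $T\to S$ are the traceless maps $\mathcal E_T\to\mathcal E_T\otimes K$.

The stack $\mathfrak M$ is the truncation of a quasi-smooth derived stack with tangent complex $R\operatorname{Hom}(E,E)_0[1]$ [STV]. So each $E$ has a *Kuranishi chart* [BBBJ, §2]. This is a smooth morphism $(U,u)\to(\mathfrak M,E)$ such that:

* $U=\{f_1=\dots=f_b=0\}$ in a smooth variety $V$, where $b=b(E)=\operatorname{ext}^2(E,E)_0$;
* $T_uV=T_uU=\operatorname{Ext}^1(E,E)_0$;
* $\mathcal Ob_U$ is the cokernel of $df:T_V|_U\to\mathcal O_U^b$.

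Thus $\operatorname{Hig}(U)\subset V\times\mathbb A^b$ is defined by the Jacobian ideal $J$ of $g=\sum y_if_i$. Fix a chart for each $E$. For $0\ne\varphi\in\operatorname{Hom}(E,E\otimes K)_0$ put
$$\lambda(E,\varphi)=\operatorname{lct}_{(u,\varphi)}(J).$$

**Lemma 2.1.** *If $\lambda(E,\varphi)>2(b+k)$ for every $\varphi\neq0$, then the conclusions of Theorem A hold on an open substack of $\mathfrak M$ containing $E$.*

*Proof.* We may assume $b>0$. The ideal $J$ is homogeneous in $y$, and $\mathbb P^{b-1}$ is proper. After shrinking $V$, we therefore have $\operatorname{lct}(J)>2(b+k)$ on $V'=V\times(\mathbb A^b\setminus0)$.

By (L1), $\operatorname{Hig}(U)\cap V'$ has dimension at most $\dim V-b-1$. Hence the locus in $U$ where $df$ is not surjective has dimension at most $\dim V-b-2$. Every component of $U$ has dimension at least $\dim V-b$. So $U$ is a complete intersection of codimension $b$, unobstructed in codimension one. The stack has dimension $-\chi(E,E)_0$, as claimed.

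We now use three results on the minimal exponent $\tilde\alpha$:

* $\tilde\alpha(U)=\tilde\alpha(g|_{V'})$ [CDMO, Thm 1.1];
* $\tilde\alpha(g)\ge\operatorname{lct}((g)+J^2)$ [CKM, Thm 1.2];
* $U$ is $k$-rational if and only if $\tilde\alpha(U)>b+k$ [CDM, Thm 1.1].

The first two give $\tilde\alpha(U)\ge\frac12\operatorname{lct}(J|_{V'})>b+k$, and the third finishes the proof. ∎

Let $\rho(E,\varphi)$ be the rank of
$$\operatorname{ad}\varphi:\operatorname{Ext}^1(E,E)\to\operatorname{Ext}^1(E,E\otimes K).$$
This is the rank of the quadratic obstruction studied in [Y2].

**Lemma 2.2.**

1. *We have $\lambda(E,\varphi)\ge\rho(E,\varphi)$.*
2. *Let $\mathcal E$ be a family over a smooth variety $S$, with $\mathcal E_s=E$. Suppose $\operatorname{Hig}(S)$ is a closed $S$-subscheme of $S\times W$ for a vector space $W$. Let $\mathfrak j\subset\mathcal O_S$ define its intersection with $S\times\{\varphi\}$. Then*
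$$\lambda(E,\varphi)\ge\operatorname{lct}_s(\mathfrak j)-\dim W.$$

*Proof.* (1) The map $\varphi$ extends to a first order deformation $\alpha$ only if $\operatorname{ad}\varphi(\alpha)=0$. Also $\operatorname{ad}\varphi$ kills the scalar summand $H^1(\mathcal O_X)$. So the tangent space of $\operatorname{Hig}(U)$ at $(u,\varphi)$ has codimension at least $\rho$ in that of $V\times\mathbb A^b$. Hence $J$ contains $\rho$ local coordinates.

(2) Étale locally, lift $(S,s)$ to $(U,u)$, compatibly with $\mathcal E_s=E$. By (L2), the threshold of $\operatorname{Hig}(S)$ in $S\times\mathbb A^b$ at $(s,\varphi)$ is at most $\lambda(E,\varphi)$. By (L3), its threshold in $S\times W$ is at most $\lambda(E,\varphi)+\dim W-b$. Now apply (L2) to $S\times\{\varphi\}$. ∎

## 3. Sheaves with a quadratic obstruction of small rank

A quantity is *bounded*, or $O(1)$, if it has a bound depending only on $X,H,r,L,a,k$ and on the bounds in the hypotheses of the statement at hand. **No bound depends on $c$.** We write $G(m)=G\otimes\mathcal O(mH)$. Effective divisors of bounded degree form a bounded family.

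Call a torsion-free sheaf *tame* if its rank, $\mu_{\max}$ and $\mu_{\min}$ are bounded. We use these standard facts.

* **(B1)** Duals and tensor products of tame bundles are tame. For a map of tame sheaves, the kernel, the image, the saturated image and the cokernel modulo torsion are tame.
* **(B2)** Tame sheaves have bounded $h^0$ and $h^2$ [HL, Thm 3.3.1].
* **(B3)** Tame sheaves with $\chi$ bounded below form a bounded family [HL, Thm 3.3.7]. In particular, they are globally generated after a bounded twist.

Call a tame bundle $G$ *thin* if $G(m)$ is generically generated by global sections for some bounded $m$. Direct sums and tensor products of thin bundles are thin. So is any tame bundle receiving a generically surjective map from a thin one.

Duals of thin bundles are also thin. Indeed, a generic isomorphism $\mathcal O^n\to G(m)$ degenerates along a divisor $D$ of bounded degree. Cramer's rule then gives a generic isomorphism $\mathcal O(-D)^n\to G^\vee(-m)$.

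**Lemma 3.1.** *Let $G$ be a tame bundle and $D$ an effective divisor of bounded degree. If $H^1(G(-D))\to H^1(G)$ has bounded rank, then $G$ is thin.*

*Proof.* The hypothesis gives $h^1(G(-D))\le h^0(G|_D)+O(1)$. Let $N\subset G|_D$ be the subsheaf generated by global sections. Boundedly many sections generate $N$ at the generic points of $D$. Since $h^1(\mathcal O_D)$ is bounded, so is $h^1(N)$.

The preimage $G'\subset G$ of $N$ contains $G(-D)$, so it is tame. Moreover
$$\chi(G')=\chi(G(-D))+\chi(N)\ge-h^1(G(-D))+h^0(G|_D)-h^1(N)\ge-O(1).$$
Apply (B3) to $G'$. ∎

**Lemma 3.2.** *Let $\varphi\ne0$ be a traceless endomorphism of a vector space $V$ in characteristic zero. Let $\mathcal A$ be the unital algebra generated by $[\varphi,\operatorname{End}V]$. If $\varphi^2\ne0$, then $\mathcal A=\operatorname{End}V$. If $\varphi^2=0$, then $\mathcal A\supset\operatorname{Hom}(V/\ker\varphi,V)$.*

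*Proof.* We may assume the field is algebraically closed. If $\mathcal A\neq\operatorname{End}V$, Burnside's theorem gives an invariant subspace $0\ne V'\ne V$. For $n\in\operatorname{Hom}(V/V',V')$ and $x\in\operatorname{End}V$,
$$\operatorname{tr}([n,\varphi]x)=\operatorname{tr}(n[\varphi,x])=0.$$
So $\varphi$ commutes with all such $n$. It therefore acts by one and the same scalar on $V'$ and on $V/V'$. This scalar is zero because $\operatorname{tr}\varphi=0$. Hence $\varphi^2=0$.

Now let $\varphi^2=0$. Write $V=V_0\oplus V_1\oplus V_2$, with $V_0=\operatorname{im}\varphi$ and $V_0\oplus V_1=\ker\varphi$. Let $p_i$ be the projections. Let $\sigma$ invert $\varphi:V_2\to V_0$ and vanish on $V_1\oplus V_2$. Then $[\varphi,\sigma]=p_0-p_2$, whose square is $p_0+p_2$. So $p_2\in\mathcal A$. Finally, $xp_2=-[\varphi,x\sigma]\,p_2\in\mathcal A$ for every $x$. ∎

**Proposition 3.3.** *Let $E\in\mathfrak M(a,c)$ and $F=E^{\vee\vee}$. If $\rho(E,\varphi)$ is bounded for some $\varphi\ne0$, then $A=\mathcal End\,F$ is thin.*

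*Proof.* Extend $\varphi$ to $F$. The space $H^1(\mathcal End\,E)$ injects into $\operatorname{Ext}^1(E,E)$ and surjects onto $H^1(A)$. The same holds after twisting by $K$, compatibly with $\operatorname{ad}\varphi$. So $\operatorname{ad}\varphi:H^1(A)\to H^1(A\otimes K)$ has bounded rank.

Let $I$ be the image of $\operatorname{ad}\varphi:A\to A\otimes K$, and let $\bar I$ be its saturation, a tame bundle. By (B1) and (B2), the map $H^1(A)\to H^1(I)$ has bounded cokernel, and $H^1(\bar I)\to H^1(A\otimes K)$ has bounded kernel. Also $H^1(I)\to H^1(I^{\vee\vee})$ is onto. Hence $H^1(I^{\vee\vee})\to H^1(\bar I)$ has bounded rank.

The determinant of $I^{\vee\vee}\to\bar I$ defines a divisor $D$ of bounded degree, and $\bar I(-D)\subset I^{\vee\vee}$. By Lemma 3.1, $\bar I$ is thin. So is $B=\bar I\otimes K^{-1}\subset A$.

The saturated image $\bar{\mathcal A}$ of the multiplication map $\bigoplus_{j=0}^{r^2}B^{\otimes j}\to A$ is therefore thin. Its generic fibre is the algebra of Lemma 3.2. So it contains $G\otimes F$, where $G=(F/\ker\varphi)^\vee$ is a nonzero tame bundle.

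The map $\bar{\mathcal A}^\vee\to(G\otimes F)^\vee$ is generically onto, so $(G\otimes F)^\vee$ and $G\otimes F$ are thin. Their tensor product surjects onto $A$. ∎

The next proof adapts Langton's elementary modifications [Lan].

**Proposition 3.4.** *Let $F$ be a tame bundle of rank $r$ and determinant $L$. If $\mathcal End\,F$ is thin, then $F$ is thin.*

*Proof.* Choose a generic basis $\theta_1,\dots,\theta_{r^2}\in H^0(\mathcal End\,F(m))$, with $m>0$ bounded. Call a locally free subsheaf $F'\subset F$ of rank $r$ *admissible* if $\theta_iF'\subset F'(m)$ for all $i$.

For admissible $F'$, the $\theta_i$ give a generic isomorphism $\mathcal O(-m)^{r^2}\to\mathcal End\,F'$. It degenerates along a divisor $D(F')\in|r^2mH|$. In particular $\mathcal End\,F'$ is tame. By (B2), the discriminant
$$\Delta(F')=r^2\chi(\mathcal O_X)-\chi(\mathcal End\,F')$$
is bounded below.

Choose an admissible $F'$ of minimal discriminant. If $F'\subset F(-C)$ for a curve $C$, replace $F'$ by $F'(C)$. After finitely many steps, $F'$ contains a basis vector of $F$ at the generic point of every curve. By Cramer's rule, $F'$ is stable under $\mathcal End\,F(-D(F))$. Hence
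$$F(-D(F))\subset F'\subset F.$$
So $F'$ is tame and its determinant lies in a bounded family. By Riemann–Roch and (B3), it remains to bound $\Delta(F')$ above.

Put $A'=\mathcal End\,F'$ and $D=D(F')$. The inclusion $A'\subset A'(D)$ factors through $\mathcal O(D-mH)^{r^2}$, so it has bounded rank on $H^1$. Thus
$$\Delta(F')\le h^1(A')+O(1)\le h^0(A'(D)|_D)+O(1).$$
The sheaf $A'(D)|_D$ has a filtration with boundedly many factors $A'(D_1)|_C$, where $0<D_1\le D$ and $C$ is an integral component of $D$. Let $\nu:\tilde C\to C$ be the normalization. It now suffices to bound the gaps between consecutive Harder–Narasimhan slopes of $\nu^*F'$.

Let $0\to N\to\nu^*F'\to Q\to0$ be a step of that filtration, with gap $\delta=\mu_{\min}(N)-\mu_{\max}(Q)$. Suppose $\delta>mH\cdot C$. Then every $\theta_i$ preserves $N$. Put $F''=\ker(F'\to\nu_*Q)$. The sheaf $P=F'/F''$ is pure of dimension one, so $F''$ is locally free and admissible.

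Let $q=\operatorname{rk}Q$. Then $\chi(P)\le\chi(Q)\le\deg Q+q$ and $\mu(\nu^*F')-\mu(Q)\ge\delta/r$. Riemann–Roch gives
$$\Delta(F'')-\Delta(F')=2r\chi(P)-2q\,c_1(F')\cdot C+q^2C^2+rq\,K\cdot C\le-2\delta+O(1).$$
By minimality of $\Delta(F')$, the gap $\delta$ is bounded. ∎

**Corollary 3.5.** *Let $E\in\mathfrak M(a,c)$, and suppose $\rho(E,\varphi)$ is bounded for some $\varphi\ne0$. Then $E$ specializes in $\mathfrak M$ to a sheaf $\bigoplus_{i=1}^rL_i\otimes I_{Z_i}$. Here the line bundles $L_i$ lie in a bounded family, and the finite subschemes $Z_i$ have total length $c+O(1)$.*

*Proof.* By the two propositions, $F(m)$ has generically independent sections $\sigma_1,\dots,\sigma_r$, with $m$ bounded. They define a full flag of the generic fibre, hence a filtration of $E$ by saturated subsheaves. Write its factors as $L_i\otimes I_{Z_i}$.

The section $\sigma_i$ shows that $L_i(m)$ is effective. Since $\bigotimes L_i=L$, the degrees of the $L_i(m)$ are bounded. So the $L_i$ lie in a bounded family, and computing $c_2$ gives the total length. The Rees construction specializes $E$ to the associated graded sheaf. ∎

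## 4. Direct sums of rank one sheaves

At these sheaves $\rho$ can stay small as $c$ grows, so we use Lemma 2.2(2).

**Lemma 4.1.** *Given an integer $\ell\ge0$ and $\Lambda>0$, there is $n_0$ with the following property. Let $Y$ be a smooth affine surface, and let $\eta\in\mathcal O(Y)$ have multiplicity at most $\ell$ at every point. Let $(c_h)_{h\in\mathcal O(Y)}$ be arbitrary constants. For $n\ge n_0$, the functions*
$$Z\longmapsto\operatorname{tr}(h\eta\mid\mathcal O_Z)-c_h,\qquad h\in\mathcal O(Y),$$
*generate an ideal on the Hilbert scheme $Y^{[n]}$ whose threshold is at least $\Lambda$ at every point.*

*Proof.* These functions are pulled back from the symmetric product $Y^{(n)}$. The map $Y^{[n]}\to Y^{(n)}$ is crepant, and $Y^n\to Y^{(n)}$ is étale in codimension one. By [KM, Prop. 5.20], it suffices to treat the ideal on $Y^n$ generated by the functions $\sum_i(h\eta)(z_i)-c_h$. Fix a point $z\in Y^n$ at which they all vanish.

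Choose a finite set $\Pi$ of primes greater than $\ell$ with $\sum_{p\in\Pi}1/p\ge\Lambda$. Choose an integer $N\ge\max\big(\sum_{p\in\Pi}p,\ (\ell+1)\Lambda\big)$, and put $n_0=N^2$.

Through each point $x$ occurring in $z$, choose a smooth analytic arc $\gamma_x(y)$ along which $\eta$ has order at most $\ell$. For $d>\ell$, we can choose $h$ so that $(h\eta)(\gamma_x(y))$ agrees with $y^d$ to any prescribed order. We can also make $h$ vanish to that order at the other points occurring in $z$. By Krull's intersection theorem, such approximations suffice to prove membership in an ideal.

*Case 1: $z$ has $N$ distinct coordinates.* Move them along their arcs, with independent parameters $y_1,\dots,y_N$, and fix the other coordinates. The pulled back ideal contains every $y_i^{\ell+1}$. Its threshold is at least $N/(\ell+1)\ge\Lambda$.

*Case 2: some point $x$ occurs at least $N$ times in $z$.* For each $p\in\Pi$, take $p$ of these coordinates and move them to
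$$\gamma_x(\zeta_p^{\,j}y_p),\qquad 0\le j<p,$$
where $\zeta_p$ is a primitive $p$-th root of unity. Fix the other coordinates. Taking $d=p$, we see that the pulled back ideal contains
$$\sum_{q\in\Pi}\sum_{j=0}^{q-1}(\zeta_q^{\,j}y_q)^p=p\,y_p^{\,p}.$$
Its threshold is at least $\sum_{p\in\Pi}1/p\ge\Lambda$.

One of the two cases occurs, and (L2) finishes the proof. ∎

**Proposition 4.2.** *Fix $\Lambda>0$ and a bounded family of line bundles. Let $E=\bigoplus L_i\otimes I_{Z_i}\in\mathfrak M$, with the $L_i$ in this family. If the total length of the $Z_i$ exceeds a bounded constant, then $\lambda(E,\varphi)\ge\Lambda$ for every $\varphi\neq0$.*

*Proof.* Put $F=\bigoplus L_i$ and $W=H^0(\mathcal End_0F\otimes K)$. The number $\Lambda'=\Lambda+\dim W$ is bounded. Number the summands so that $Z_1$ has the largest length, and call that length $n$.

*Step 1: coordinates.* Choose a bounded $m$ such that $K(m)$ and all $L_i(m)$ are globally generated. Choose sections of these bundles and of $\mathcal O(1)$ that vanish nowhere on $\bigcup Z_i$. Let $D$ be the sum of their divisors. Then $D$ has bounded degree, $Y=X\setminus D$ is affine, and the sections trivialize $K$ and the $L_i$ on $Y$.

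Say that a function on $Y$ has *bounded degree* if it lies in $H^0(\mathcal O(jD))$ for a bounded $j$. A nonzero function of bounded degree has bounded multiplicity, at most $jD\cdot H$, at every point of $Y$. On $Y$, the map $\varphi$ is a traceless matrix of functions of bounded degree.

*Step 2: a conjugation.* Pick $x\in Y$ with $\varphi(x)\ne0$. The $SL_r$-orbit of $\varphi(x)$ is irreducible and spans $\mathfrak{sl}_r$. So some conjugate of $\varphi(x)$ has nonzero entries in both positions $(1,2)$ and $(2,1)$.

Write the conjugating matrix as a product of boundedly many elementary matrices, and multiply their off-diagonal entries by a variable $t$. This gives $\gamma(t)\in SL_r(\mathbb C[t])$ with $\gamma(0)=1$, such that
$$\eta(t):=(\gamma\varphi\gamma^{-1})_{12}\,(\gamma\varphi\gamma^{-1})_{21}=\sum_{j=e}^{d}t^j\eta_j,\qquad\eta_e\ne0 .$$
Here $d$ is bounded, and the functions $\eta_j\in\mathcal O(Y)$ have bounded degree.

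*Step 3: a family.* Choose a bounded integer $N>d\Lambda'$ and a nonconstant function $\xi$ of bounded degree. Let $P\subset\mathcal O(Y)$ be the span of $1,\xi,\dots,\xi^N$. Put $S=P\times Y^{[n]}$ and $s=(0,Z_1)$. For $(v,Z)\in S$, let $\mathcal E_{v,Z}$ be the kernel of the surjection
$$F\longrightarrow F|_Y=\mathcal O_Y^r\xrightarrow{\ \gamma(v)\ }\mathcal O_Y^r\longrightarrow\mathcal O_Z\oplus\mathcal O_{Z_2}\oplus\dots\oplus\mathcal O_{Z_r}.$$
This is a flat family in $\mathfrak M$ over the smooth variety $S$, and $\mathcal E_s=E$.

For any $T\to S$, the sheaves $\mathcal E_T$ and $F_T$ agree outside a subscheme finite over $T$. So every map $\mathcal E_T\to\mathcal E_T\otimes K$ extends uniquely to a map $F_T\to F_T\otimes K$. Thus $\operatorname{Hig}(S)$ is the closed subscheme of $S\times W$ of maps preserving $\mathcal E$. By Lemma 2.2(2), it suffices to prove $\operatorname{lct}_s(\mathfrak j)\ge\Lambda'$.

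*Step 4: the trace identity.* Put $\psi=\gamma(v)\varphi\gamma(v)^{-1}$. Over the subscheme of $S$ defined by $\mathfrak j$, we have
$$\psi_{12}I_{Z_2}\subset I_Z,\qquad\psi_{21}I_Z\subset I_{Z_2}.$$
So for $h\in\mathcal O(Y)$, multiplication by $h\psi_{12}$ and by $\psi_{21}$ defines maps $\alpha:\mathcal O_{Z_2}\to\mathcal O_Z$ and $\beta:\mathcal O_Z\to\mathcal O_{Z_2}$. These are maps of vector bundles on that subscheme. Since $\operatorname{tr}(\alpha\beta)=\operatorname{tr}(\beta\alpha)$, we obtain
$$\operatorname{tr}\big(h\,\eta(v)\mid\mathcal O_Z\big)-\operatorname{tr}\big(h\,\eta(v)\mid\mathcal O_{Z_2}\big)\in\mathfrak j. \tag{1}$$

*Step 5: a blow-up.* Let $\tilde S=\operatorname{Bl}_0P\times Y^{[n]}$, with exceptional divisor $\Theta$, so that $K_{\tilde S/S}=N\Theta$. Locally $v=\tau w$, where $\tau$ is an equation of $\Theta$ and $w$ takes values in $P\setminus0$. Then $\eta(v)=\tau^e\eta'$, where $\eta'=\sum_j\tau^{j-e}w^j\eta_j$.

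Let $\mathfrak j'$ be the ideal generated by the expressions (1) with $\eta'$ in place of $\eta(v)$. Then
$$\mathfrak j\,\mathcal O_{\tilde S}\supset\mathcal O(-e\Theta)\,\mathfrak j'.$$
At a point of the exceptional divisor of $\operatorname{Bl}_0P$, the function $\eta'=w^e\eta_e$ is nonzero and has bounded degree. Apply Lemma 4.1 on the copy of $Y^{[n]}$ over that point. By (L2), once $n$ exceeds a bounded constant, $\operatorname{lct}(\mathfrak j')\ge\Lambda'$ along $\Theta$. By properness, this holds over a neighbourhood of $s$.

For every divisorial valuation $\nu$ centred in this neighbourhood, the log discrepancies satisfy
$$A_S(\nu)=A_{\tilde S}(\nu)+N\nu(\Theta)\ge\Lambda'\big(\nu(\mathfrak j')+e\,\nu(\Theta)\big)\ge\Lambda'\nu(\mathfrak j).$$
Hence $\operatorname{lct}_s(\mathfrak j)\ge\Lambda'$. ∎

## 5. Singularities of the moduli spaces

**Proof of Theorem A.** By (B2), there is a bounded $b_0$ with $b(E)\le b_0$ for all $E\in\mathfrak M(a,c)$. If $\rho(E,\varphi)>2(b_0+k)$ for every $\varphi\ne0$, apply Lemmas 2.2(1) and 2.1.

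Otherwise $E$ specializes to a direct sum $E_0$ as in Corollary 3.5. Then $b(E_0)\le b_1$ for a bounded $b_1$. For $c\gg0$, Proposition 4.2 gives $\lambda(E_0,\varphi_0)>2(b_1+k)$ for every nonzero traceless $\varphi_0:E_0\to E_0\otimes K$. By Lemma 2.1, the conclusions hold on an open substack containing $E_0$. This substack also contains $E$. ∎

**Proof of Theorem B.** Write $M_H(c)=R/\!\!/GL_N$, where $R$ is the usual locus of semistable quotients of determinant $L$ in a Quot scheme. A $\mathbb G_m$-torsor over $R$ is smooth over $\mathfrak M(0,c)$. So $R$ has rational singularities. Reductive quotients preserve rational singularities [Bou], which proves the first claim.

The stack of stable sheaves is a $\mu_r$-gerbe over the stable locus. So that locus is lci with rational singularities. Gorenstein rational singularities are canonical [KM, Cor. 5.24]. ∎

For Theorem C we also need canonical singularities at strictly semistable points.

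**Proposition 5.1.** *Let $c\gg0$, with a threshold depending only on $X,H,r,L$. Let $H'$ be a polarization such that every $H'$-semistable sheaf with our invariants*

1. *is $\mu_H$-semistable, and*
2. *has Jordan–Hölder factors $E_i$ with $c_1(E_i)/\operatorname{rk}E_i$ numerically equal to $L/r$.*

*Then $M=M_{H'}(c)$ is Gorenstein with canonical singularities. The locus $M^\circ$ of stable sheaves with $\operatorname{Ext}^2(E,E)_0=0$ has complement of codimension at least two.*

*Proof.* By (1), the proof of Theorem B shows that $M$ has rational singularities.

We bound the strictly semistable locus with the Euler form, as in [Bob]. Such a sheaf is an extension of $E''$ by $E'$, both semistable, of ranks $r'',r'$ and discriminants $\Delta'',\Delta'\ge0$. By (2), $\Delta'/r'+\Delta''/r''=\Delta/r$. Hence
$$-\chi(E',E'')=\frac{r''\Delta'}{2r'}+\frac{r'\Delta''}{2r''}+O(1)\ge\frac{\Delta}{2r}-O(1).$$
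All $\operatorname{Hom}$ and $\operatorname{Ext}^2$ groups among $E'$ and $E''$ have bounded dimension. So the number of parameters for these extensions is at most
$$\operatorname{ext}^1(E',E')+\operatorname{ext}^1(E'',E'')+\operatorname{ext}^1(E'',E')=\Delta+\chi(E',E'')+O(1).$$
Thus for $c\gg0$ the strictly semistable locus has codimension at least two, both in the stack and in $M$. Together with Theorem A, this proves the claim about $M^\circ$.

Consider the equivariant line bundle $\det R\operatorname{Hom}(\mathcal E,\mathcal E)$ on the Quot locus $R$. At a polystable sheaf $E=\bigoplus E_i\otimes W_i$, the factor $GL(W_i)$ of the stabilizer acts on its fibre by $\det^{\chi(E,E_i)-\chi(E_i,E)}$. This exponent is zero by (2) and Riemann–Roch. By Kempf's descent criterion [HL, Thm 4.2.15], the bundle descends to $M$.

On $M^\circ$ the descended bundle is the canonical bundle. Since $M$ is normal, $\omega_M$ is therefore invertible. Apply [KM, Cor. 5.24] again. ∎

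Now let $X$ be minimal of Kodaira dimension one. Then $K^2=0$, and $K$ is numerically a positive multiple of a fibre of the elliptic fibration. For $t\ge0$, call $H_t=H+tK$ *suitable* if all $H_t$-semistable sheaves with the given invariants are semistable on the generic fibre. This holds when $t$ is large in terms of $c$ [HL, §5.3].

**Corollary 5.2.** *Let $X$ be minimal of Kodaira dimension one, and let $r=2$. For $c\gg0$ and every suitable $H_t$, the space $M_{H_t}(c)$ has rational singularities, and its stable locus has canonical singularities.*

For $L=\mathcal O_X$, this answers [Y3, Problem 1.4] for large $c$ and these polarizations.

*Proof.* The stack is smooth at unobstructed sheaves. So it suffices to show that an $H_t$-semistable $E$ with a nonzero traceless $\varphi:E\to E\otimes K$ lies in $\mathfrak M(K\cdot H,c)$.

Otherwise $E$ has a Harder–Narasimhan sequence $0\to E'\to E\to E''\to0$ for $H$, in which $\xi=c_1(E')-c_1(E'')$ satisfies $\xi\cdot H>K\cdot H>0$. Then $\operatorname{Hom}(E',E''\otimes K)=0$. So $\varphi$ preserves $E'$ and acts on it by some $\alpha\in H^0(K)$.

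The nonzero map $\varphi-\alpha$ embeds $E''$ in $E\otimes K$. Semistability on the generic fibre gives $\xi\cdot K\ge0$. Hence $\xi\cdot H_t>0$, contradicting the $H_t$-semistability of $E$. ∎

## 6. Proof of Theorem C

Let $X$ be minimal of general type, with canonical model $\pi:X\to\bar X$. Let $Z$ be the sum of the fundamental cycles over the rational double points of $\bar X$. It is the scheme-theoretic preimage of these points.

Following Li [Li], we produce pluricanonical sections by restricting sheaves to pluricanonical curves. These curves miss $Z$, so we first show that a general bundle has no moduli along $Z$. If $K$ is ample, Lemma 6.1 is not needed.

**Lemma 6.1.** *In the stack of bundles $G$ on $Z$ of given rank and determinant, those with $H^1(Z,\mathcal End\,G)=0$ form a dense open substack.*

*Proof.* We may assume that $Z=\sum n_iC_i$ is connected. Line bundles on $Z$ are determined by their multidegrees. After a sufficiently ample twist, any two bundles of rank $r$ with the same determinant are extensions of that determinant by $\mathcal O_Z^{r-1}$. So they lie in one family over an affine space. As the vanishing condition is open, it suffices to find one such $G$ in each multidegree.

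Work on the resolution $X^+$ of the complete local ring of the singular point. Call a bundle $G$ on $X^+$ *rigid* if $\operatorname{Ext}^1(G,G)=0$. Since $H^2$ vanishes on $X^+$, a rigid bundle has $H^1(\mathcal End\,G)=0$ on $Z$ and on each $C_i$.

Identify multidegrees $d=(d_i)$ with the weight lattice $\mathsf P$ of the corresponding ADE root system. The simple roots are $\alpha_i=(-C_i\cdot C_j)_j$. Let $\Sigma\subset\mathsf P$ be the set of multidegrees of rigid bundles of rank $r$. We show that $\Sigma=\mathsf P$.

By [AV], there are globally generated bundles $R_i$ of rank $n_i$ with $\deg R_i|_{C_j}=\delta_{ij}$ and $H^1(R_i^\vee)=0$. Any direct sum of copies of $\mathcal O$ and the $R_i$ is therefore rigid. So $\Sigma$ contains the alcove
$$\Big\{d:\ d_i\ge0,\ \sum n_id_i\le r\Big\}.$$
Twisting by line bundles shows that $\Sigma$ is invariant under translation by $r\mathsf P$. The alcove meets every orbit of the group generated by these translations and the Weyl group. It remains to prove invariance under the simple reflections $s_i$. We use the familiar spherical twist along $C=C_i$.

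Let $G$ be rigid. Then $G|_C=\mathcal O(j)^p\oplus\mathcal O(j+1)^{r-p}$ with $0<p\le r$. Put $Q=\mathcal O_C(j)^p$ and $G'=\ker(G\to Q)$. The bundle $G'$ has multidegree $d+p\alpha_i$, which is congruent to $s_i(d)$ modulo $r\mathsf P$. We claim that $G'$ is rigid.

The bundle $G'|_C$ is an extension of $\mathcal O(j+1)^{r-p}$ by $\mathcal O(j+2)^p$. So $\operatorname{Hom}(G',Q)=0$, and
$$\operatorname{Ext}^1(G',G')=\ker\big(\operatorname{Ext}^1(G',G)\to\operatorname{Ext}^1(G',Q)\big).$$
Composing the last map with the connecting map to $\operatorname{Ext}^2(Q,Q)$ gives
$$\operatorname{Ext}^1(G',G)\longrightarrow\operatorname{Ext}^2(Q,G)\longrightarrow\operatorname{Ext}^2(Q,Q).$$
The first arrow is injective because $G$ is rigid. The second is Serre dual to the isomorphism $\operatorname{Hom}(Q,Q)\to\operatorname{Hom}(G,Q)$. So $G'$ is rigid. ∎

We use two results of Gieseker–Li and O'Grady, stated in [OG2, Thms 0.1 and 1.1]. For $c\gg0$:

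* $M_H(c)$ is nonempty and irreducible, and its general point is a $\mu_H$-stable bundle;
* for any line bundle $B$ fixed in advance, the general $E\in M_H(c)$ has $H^0(\mathcal End_0E\otimes B)=0$.

**Step 1: a model with canonical singularities.** The walls for our invariants are locally finite in the ample cone [HL, §4.C]. Choose a rational polarization $H'$ near $H$ such that the segment $(H,H']$ meets no wall. Then $H'$ satisfies both hypotheses of Proposition 5.1, and $\mu_H$-stable sheaves are $H'$-stable.

So $M_H(c)$ is birational to a connected component $M$ of $M_{H'}(c)$. The variety $M$ is projective, Gorenstein and canonical. Its pluricanonical sections lift to any resolution, so it suffices to show that $\omega_M$ is big.

**Step 2: a general bundle.** Fix $m$ such that $mK_{\bar X}$ is very ample, and fix a smooth curve $C_0\in|mK|$. For $c\gg0$, Serre duality shows that a general $E\in M$ satisfies
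$$H^2(\mathcal End_0E)=H^2(\mathcal End_0E(-Z))=H^2(\mathcal End_0E(-C_0))=0.$$
Hence restriction to the stacks of bundles with fixed determinant on $Z$ and on $C_0$ is smooth at $E$. Using Lemma 6.1, we can therefore fix a bundle $E\in M^\circ$ such that $E|_{C_0}$ is stable and $H^1(Z,\mathcal End\,E|_Z)=0$.

Base change for top cohomology gives $R^1\pi_*\mathcal End\,E=0$. Serre vanishing on $\bar X$ and duality on $X$ then give
$$H^1(\mathcal End_0E(-nK))=0\qquad\text{for }n\gg0. \tag{2}$$
Fix such an $n$ of the form $n=Nm$.

**Step 3: $E|_C$ is stable for general $C\in|nK|$.** By openness of stability for pure sheaves, it suffices to treat a nodal union $C'=\Gamma_1+\dots+\Gamma_N$ of general members of $|mK|$. Each $E|_{\Gamma_i}$ is stable. They all have the same Euler characteristic $\chi_0$, and each $\Gamma_i$ contains the same number $\epsilon$ of nodes.

Let $0\ne G\subset E|_{C'}$ have rank $r_i$ on $\Gamma_i$, and let $G_i\subset E|_{\Gamma_i}$ be the saturation of its image. Gluing at a node of $\Gamma_i\cap\Gamma_j$ imposes at least $\max(r_i,r_j)$ conditions on $G_i\oplus G_j$. Therefore
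$$\chi(G)\le\sum_i\chi(G_i)-\sum_{\text{nodes}}\max(r_i,r_j)\le\Big(\frac{\chi_0}{r}-\frac\epsilon2\Big)\sum_ir_i .$$
Equality holds exactly when $G=E|_{C'}$. Since all $\Gamma_i$ have the same degree, $E|_{C'}$ is stable.

**Step 4: bigness.** Take a general smooth $C\in|nK|$, which has genus at least three. Let $M^C\subset M^\circ$ be the open set of sheaves that are locally free along $C$. Its complement in $M$ has codimension at least two. Indeed, choose one sheaf in each component of the non-locally-free locus of $M^\circ$. A general $C$ avoids the singular points of all these sheaves.

Let $\mathrm{Bun}$ be the smooth stack of bundles on $C$ of rank $r$ and determinant $L|_C$. Let $\mathcal D=\det R\Gamma(C,\mathcal End(-))$, a line bundle on $\mathrm{Bun}$. On the stable locus, $\mathcal D$ is the canonical bundle of the moduli space of bundles on $C$, and that canonical bundle is anti-ample [DN]. So sections of a high power of $\mathcal D^{-1}$ embed the moduli space of stable bundles. These sections extend to all of $\mathrm{Bun}$, since the non-stable locus has codimension at least two.

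The complex $R\mathcal Hom(\mathcal E,\mathcal E)$ descends to $M^C\times X$, even if no universal sheaf exists. It is self-dual, so its Chern character is $r^2-\Delta(\mathcal E)$ up to degree three. Write $p:M^C\times X\to M^C$ for the projection and $\operatorname{res}$ for restriction to $C$. Grothendieck–Riemann–Roch gives, in $\operatorname{Pic}(M^C)\otimes\mathbb Q$,
$$c_1(\omega_M)=\tfrac12\,p_*\big(\Delta(\mathcal E)\cdot K\big),\qquad c_1(\operatorname{res}^*\mathcal D)=-p_*\big(\Delta(\mathcal E)\cdot C\big).$$
Thus $\operatorname{res}^*\mathcal D^{-1}$ and $\omega_M^{2n}$ agree up to torsion on $M^C$.

By Step 3, $E|_C$ is stable. By (2), the differential
$$H^1(\mathcal End_0E)\to H^1(\mathcal End_0E|_C)$$
of $\operatorname{res}$ at $E$ is injective. So sections of some power of $\omega_M$ on $M^C$ define a rational map that is generically finite onto its image. These sections extend to $M$ by normality. Hence $\omega_M$ is big, and Theorem C follows from Step 1. ∎
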